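\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\e}{{\rm e}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\1}{{\mathbf 1}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\bh}{{\mathbf h}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}

\title{Kloosterman sums over primes at almost every level}
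\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove unconditionally that, for any fixed $0<\theta<1$ and almost all squarefree $m$ of size $x^\theta$, the sum $\sum_{p\le x}\Kl(1,mp)$ is of smaller order than the bound given by Weil's theorem. We also obtain cancellation in $\sum_{n\le x}\mu(n)z^{\omega(n)}\Kl(1,n)$ for every complex $z$ with $|z|>1.073$. Both results come from an estimate for bilinear forms in the modulus of a Kloosterman sum. Its proof uses closed walks on Farey fractions, sums of products of Kloosterman sums, and the method of Maier and Tenenbaum for close divisors.
\end{abstract}

\maketitle

\section{Introduction}

\subsubsection*{Kloosterman sums over primes}

We study the real numbers
$$ \Kl(a,n)=\frac1{\sqrt n}\sum_{\substack{u \bmod n\\ (u,n)=1}}\e\Big(\frac{u+a\bar u}{n}\Big) $$
as functions of the modulus $n$. They satisfy Weil's bound $|\Kl(a,n)|\le\tau(n)$, and
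\begin{equation}\label{eq:twisted}
\Kl(a,mn)=\Kl(a\bar n^2,m)\Kl(a\bar m^2,n)\qquad\text{if }(m,n)=1.
\end{equation}
Katz's horizontal Sato--Tate conjecture predicts that
\begin{equation}\label{eq:conj}
\sum_{p\le x}\Kl(1,p)=o(\pi(x)).
\end{equation}
The Kuznetsov formula controls sums of $\Kl(1,n)$ over the multiples $n\le x$ of any $q\le x^{1/2-\epsilon}$. Fouvry and Michel~\cite{FM07} fed this into a sieve and found sign changes on moduli with at most $23$ prime factors. After many improvements this number stands at $3$, by work of Matom\"aki and Xi~\cite{MX} and of Hu, Liu and Zhang~\cite{HLZ}; see~\cite{MX} for the history, including a concurrent manuscript of Liu. By another method, Li and Zhong~\cite{LZ} obtained cancellation on a sparse weighted set of products of exactly three primes.

Because of the parity problem, a sieve cannot isolate primes without further input. Drappeau and Maynard~\cite{DM} took this input from exceptional characters, and proved~\eqref{eq:conj} along a sequence of $x$ if such characters exist. A proof that they do not exist has since been announced~\cite{OAI-Siegel}. The other usual input is a bound for the bilinear forms $\sum_{m,n}\alpha_m\beta_n\Kl(1,mn)$, and to our knowledge no cancellation was known in these for general coefficients. We prove such a bound, and use it to sum Kloosterman sums over primes.

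\subsubsection*{Almost all levels}

The moduli attached to the group $\Gamma_0(m)$ are the multiples of $m$, so the analogue of~\eqref{eq:conj} at level $m$ concerns $\Kl(1,mp)$. For squarefree $m$, put
$$ \kappa(m)=\frac1{\varphi(m)}\sum_{\substack{c\bmod m\\(c,m)=1}}|\Kl(c^2,m)|. $$
This function is multiplicative, and by~\cite[Lemme~2.4]{FM03}
\begin{equation}\label{eq:kappa}
\kappa(p)=\frac{8}{3\pi}+O(p^{-1/4}).
\end{equation}
Since $\Kl(1,p)$ never vanishes, we have $\kappa(m)\ge\tau(m)^{-C_0}$ for an absolute constant $C_0$. Weil's bound at $p$, together with the equidistribution of $p$ modulo $m$, bounds $|\sum_{p\le x}\Kl(1,mp)|$ by $(2+o(1))\kappa(m)\pi(x)$ for almost all $m\le x^{1-\epsilon}$. Our main result replaces the constant $2$ by an arbitrarily small one.

\begin{theorem}\label{thm:primes}
Let $\epsilon>0$, let $x$ be large in terms of $\epsilon$, and let $x^\epsilon\le M\le x^{1-\epsilon}$. Then all but at most $\epsilon M$ of the squarefree integers $m\in(M,2M]$ satisfy
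$$ \Big|\sum_{p\le x}\Kl(1,mp)\Big|\le\epsilon\,\kappa(m)\pi(x). $$
\end{theorem}

Thus the conclusion of~\cite{DM} holds with no hypothesis on $L$-functions, and for every large $x$, at almost all levels of size an arbitrarily small power of $x$. When $M>x^{1/2+\epsilon}$ we can also bound the sum of the absolute values from below, which gives sign changes.

\begin{corollary}\label{cor:signs}
Let $\epsilon>0$, let $x$ be large in terms of $\epsilon$, and let $x^{1/2+\epsilon}\le M\le x^{1-\epsilon}$. For all but at most $\epsilon M$ of the squarefree $m\in(M,2M]$, the numbers $\Kl(1,mp)$ with $p\in(x,2x]$ take both signs.
\end{corollary}

The next result is also sensitive to parity, and has no exceptional set.

\begin{theorem}\label{thm:mobius}
Let $z\in\C$ be fixed, with $|z|>3\pi/(8\log3)=1.0723\ldots$ Then, as $x\to\infty$,
$$ \sum_{n\le x}\mu(n)z^{\omega(n)}\Kl(1,n)=o\big(x(\log x)^{\frac{8|z|}{3\pi}-1}\big). $$
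\end{theorem}

The function inside the $o(\cdot)$ is the exact order of $\sum_{n\le x}|z|^{\omega(n)}|\Kl(1,n)|$, by work of Jiang and Lau~\cite{JL}; see also Xi~\cite{Xi}. Both theorems rest on the following estimate.

\begin{theorem}\label{thm:bilinear}
Let $\epsilon,A>0$, let $X$ be large, and let $X^\epsilon\le M\le X^{1/2-\epsilon}$. There is a set $\mathcal G$, consisting of all but at most $\epsilon M$ of the squarefree integers in $(M,2M]$, such that for all complex coefficients with $|\alpha_m|,|\beta_n|\le1$,
$$ \sum_{m\in\mathcal G}\ \sum_{\substack{n\le X/M\\ P^+(n)\le X^{1/2-\epsilon}}}\alpha_m\beta_n\,\mu^2(mn)\Kl(1,mn)\ll_{\epsilon,A}\frac{X}{(\log X)^A}. $$
\end{theorem}

The moduli excluded by the condition on $P^+(n)$ are essentially those which the Kuznetsov formula can treat, and this is why we reach primes. The proof uses the factorization of a typical $m$, so it does not give~\eqref{eq:conj} itself. It also misses the case $z=1$ of Theorem~\ref{thm:mobius}, for a reason explained in the next section.

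\subsection*{Notations}

We write $\e(u)=\e^{2\pi iu}$, and $m\sim M$ for $M<m\le2M$. The functions $\tau(n)$ and $\omega(n)$ count the divisors and the prime divisors of $n$. The largest and least prime factors are $P^+(n)$ and $P^-(n)$, where $P^+(1)=1$ and $P^-(1)=\infty$. The letters $p$ and $P$ denote primes. A dyadic interval is one of the form $(2^j,2^{j+1}]$. Throughout, $L=\log X$, and $X$ is large in terms of all fixed parameters.

\section{Outline}

By~\eqref{eq:twisted}, a factorization $\nu=N_1N_2N_3$ writes $\Kl(1,\nu)$ as a product of three numbers, of which the $i$-th depends only on the pair $(N_i,\ \nu/N_i\bmod N_i)$. We treat these numbers as unknowns. If each $N_i$ is below $\sqrt\nu$, there are more moduli than unknowns, so the product should not correlate with a random function of $\nu$. A spectral argument proves this once the number of moduli exceeds, by a power, the square root of the number of triples of unknowns. As it stands these two quantities are equal. We gain a power by including in $\nu$ one more prime $P$, taken from $m$.

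The randomness comes from a further divisor $m_0$ of $m$. We need the factors of $\Kl(1,m_0\nu)$ at $m_0$ and $P$ to be almost independent for different $\nu$, as $m_0$ varies. The spectral argument asks for independence up to a large power of $X$. By passing to a tensor power, we can make do with a large power of $\log X$.

To prove this independence we take $m_0=p\ell ab$ with $a\asymp b$. Here $\ell$ runs through a set $\Lambda$ with many elements but small least common multiple $T$. The factors at $a$ and $b$ are again treated as unknowns. They are attached to two fractions with
$$ \frac{b'}b-\frac{a'}a=\frac{T/\ell}{ab}, $$
so we obtain a graph on Farey fractions whose edges are very short. Its closed walks come in families parametrized by linear forms in two variables. Along each nondegenerate family the Kloosterman sums modulo $p$ cancel, by the work of Deligne and Katz.

We therefore need $m$ to have two large divisors $a\asymp b$. If each prime $p$ divides $m$ with probability about $\vartheta/p$, the method of Maier and Tenenbaum~\cite{MT} supplies them when $\vartheta\log3>1$. In Theorem~\ref{thm:primes} we have $\vartheta=1$. In Theorem~\ref{thm:mobius} we have $\vartheta=8|z|/3\pi$, which accounts for the condition on $z$. Finally, neither the bilinear estimate nor the Kuznetsov formula covers the moduli with a prime factor very close to $X^{1/2}$. For these we use the idea of Drappeau and Maynard~\cite{DM}, after Hooley~\cite{Hooley} and Fouvry and Michel~\cite{FM03}, that a narrow central range is negligible because $8/3\pi<1$.

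Several other ingredients have precedents. The closest to our Farey graph is the work of Li and Zhong~\cite{LZ}, who use determinants of the form $T/\ell$ to attach Kloosterman sums to the vertices of a graph, for special configurations of primes. The idea of drawing the cancellation from one auxiliary prime, while eliminating the other local factors as arbitrary functions, is borrowed from~\cite{OAI-Ostmann}. A trace method on a graph with short edges appears in~\cite{HR}. The spectral argument is the one used to refute semirandom XOR formulas~\cite{AGK,HKM}, which was extended to almost independent signs in~\cite{GLY}. Its first Cauchy--Schwarz step occurs for Kloosterman sums in~\cite[Proposition~7.2]{FM07}.

\section{Preparatory Lemmas}

\subsection{Level of distribution and mean values}

The first lemma is~\cite[Corollary~3.2]{DM} for the trivial character. It goes back to~\cite[Proposition~2.1]{FM07}.

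\begin{lemma}\label{lem:typeI}
For each $\gamma>0$ there is $\eta>0$ such that, for smooth $\phi$ with compact support in $(0,\infty)$,
$$ \sum_{q\le X^{1/2-\gamma}}\Big|\sum_{n\equiv0\bmod q}\mu^2(n)\phi\Big(\frac nX\Big)\Kl(1,n)\Big|\ll_{\gamma,\phi}X^{1-\eta}. $$
\end{lemma}

\begin{lemma}
Let $B,\delta>0$. Let $q$ be squarefree, $(c,q)=1$, and let $J\subset(0,Y]$ be an interval of length $|J|\ge qY^\delta$, where $Y\ge2$. Let $h$ be multiplicative and supported on squarefree numbers, with $0\le h(p)\le B$. Then
\begin{align}
\sum_{n\in J,\ (n,q)=1}h(n)|\Kl(\overline{cn}^2,q)|&\ll_{B,\delta}\kappa(q)\frac{|J|}{\log Y}\exp\Big(\sum_{p\le Y}\frac{h(p)}p\Big),\label{eq:shiu}\\
\sum_{p\in J,\ p\nmid q}|\Kl(\overline{cp}^2,q)|&\ll_\delta\kappa(q)\frac{|J|}{\log Y}.\label{eq:BT}
\end{align}
\end{lemma}

\begin{proof}
In each reduced class modulo $q$, apply Shiu's theorem~\cite{Shiu} or the Brun--Titchmarsh inequality.
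\end{proof}

\subsection{Sums of products}

Define $f_n(c)=\mu^2(n)\tau(n)^{-1}\Kl(\bar c^2,n)$ if $(c,n)=1$, and $f_n(c)=0$ otherwise. Then $f_n$ has period $n$ and takes values in $[-1,1]$. For all positive integers $m,n$ we have
\begin{equation}\label{eq:f}
f_{mn}(c)=f_m(cn)f_n(cm),
\end{equation}
both sides being zero if $(m,n)>1$.

\begin{lemma}\label{lem:products}
Let $p$ be odd, and let $c_1,\dots,c_n\in\F_p$ satisfy $c_1\ne\pm c_i$ for $i\ge2$. Then
$$ \Big|\sum_{u\in\F_p^\times}\prod_{i\le n}f_p(c_iu^2)\Big|\le2\sqrt p. $$
\end{lemma}

\begin{proof}
We may assume that no $c_i$ is zero. The sum is
$$ 2^{-n}\sum_{\chi^4=1}\ \sum_{v\in\F_p^\times}\chi(v)\prod_{i\le n}\Kl(\bar c_i^2v,p). $$
The normalized Kloosterman sheaf is lisse on $\mathbb G_m$, of rank $2$ and weight $0$. It is tame at $0$ and has slopes $1/2$ at $\infty$ \cite[Theorem~4.1.1]{Katz}. The direct sum of distinct multiplicative translates of it has geometric monodromy group the full product of copies of $\mathrm{SL}_2$ \cite[Example~2.3 and Lemma~2.4]{FKM}.

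Consider the tensor product of our $n$ translates. The element $-1$ in the copy of $\mathrm{SL}_2$ belonging to $\bar c_1^2$ acts on it by $-1$. As the monodromy group is connected, no subgroup of finite index in the geometric fundamental group has a nonzero invariant vector. Hence, after twisting by the Kummer sheaf of $\chi$, only $H^1_c$ is nonzero. Its dimension is the Swan conductor at $\infty$, which is at most $2^{n-1}$. By Deligne's theorem each inner sum is at most $2^{n-1}\sqrt p$ in modulus.
\end{proof}

\subsection{A sum over Farey fractions}

\begin{proposition}\label{prop:farey}
Fix $r\ge1$. Let $\Lambda$ be a finite set of positive integers whose least common multiple $T$ is large in terms of $r$. Let $p$ be a prime and $q_1,\dots,q_r$ positive integers coprime to $p$, with
$$ \log p\ge(\log T)^3,\qquad p,q_1,\dots,q_r\le Q^{1/5}. $$
Let $\nu_1,\dots,\nu_r$ be coprime to $p$, with $\nu_1\not\equiv\pm\nu_i\bmod p$ for $i\ge2$. Let $U_a,V_b,H_\ell,g_i:\Z\to[-1,1]$ have periods $a,b,\ell,q_i$ respectively. Then
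$$ S:=\sum_{\ell\in\Lambda}\sum_{\substack{Q<a,b\le6Q\\(a,b)=(ab,T)=1}}U_a(\ell b)V_b(\ell a)H_\ell(ab)\prod_{i\le r}f_p(\nu_i\ell ab)g_i(\ell ab)\ll_rQ^2\sqrt{|\Lambda|\log T}. $$
\end{proposition}

\begin{proof}
\emph{The graph.} Let $\cF\subset\R/\Z$ be the set of reduced fractions with denominator in $(Q,6Q]$. We form a bipartite graph on two copies of $\cF$. Join $\xi=a'/a$ on the left to $\zeta=b'/b$ on the right, by an edge with label $\ell\in\Lambda$, if $\zeta-\xi\equiv T/(\ell ab)\bmod1$. For suitable numerators this means that
\begin{equation}\label{eq:det}
ab'-a'b=T/\ell .
\end{equation}
Given $\xi$ and $\ell$, this fixes $b$ modulo $a$, and symmetrically. So all degrees are at most $5|\Lambda|$. Give the edge the weight $W_\ell(ab)$, where
$$ W_\ell(n)=\1_{(n,T)=1}H_\ell(n)\prod_{i\le r}f_p(\nu_i\ell n)g_i(\ell n), $$
and let $\bA$ be the resulting $\cF\times\cF$ matrix.

The edges with $(ab,T)=1$ correspond bijectively to the triples $(\ell,a,b)$ in $S$. By~\eqref{eq:det} we have $\ell b\equiv-T\overline{a'}\bmod a$ and $\ell a\equiv T\overline{b'}\bmod b$. Therefore
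$$ S=\sum_{\xi,\zeta\in\cF}u(\xi)\bA(\xi,\zeta)v(\zeta) $$
for some functions $u,v$ bounded by $1$.

\emph{Reduction to a trace.} Cut $\R/\Z$ into $K=\lfloor Q^2/T^2\rfloor$ equal arcs $I$. Each contains $O(T^2)$ points of $\cF$. There are $O(Q^2T)$ edges, and a random rotation of the arcs separates the ends of a given edge with probability at most $1/T$. So we may choose the arcs so that $O(Q^2)$ edges are separated. Writing $\bA_I$ for the diagonal block of $I$, we get
$$ S\ll Q^2+T^2\sum_I\|\bA_I\|. $$
For each nonzero block there is a unit vector $w_I$ supported in $I$ with $\|\bA_I\|^2\le\langle\bA\bA^*w_I,w_I\rangle$. These vectors are orthonormal, so Jensen's inequality gives $\sum_I\|\bA_I\|^{2s}\le\tr(\bA\bA^*)^s$. We take $s=\lceil\log T\rceil$. By H\"older's inequality and $T^{1/s}\ll1$,
$$ S\ll Q^2+Q^2\big(Q^{-2}\tr(\bA\bA^*)^s\big)^{1/2s}. $$

The trace is a sum over closed walks of length $2s$. A walk which uses each of its edges at least twice has at most $s$ distinct edges. The number of such walks is $\ll Q^2(Cs|\Lambda|)^s$ with $C$ absolute, which is acceptable. It remains to show that the walks using some edge exactly once contribute $O_r(Q^2)$.

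\emph{Shapes.} Lift a closed walk to $\R$, starting from $a'/a\in[0,1)$. Each step has length at most $T/Q^2$, so the lift is closed and lies in an interval of length less than $1$. Choose $c,c'$ with $ac'-a'c=1$ and $0\le c<a$. For each vertex $b'/b$ of the lift, write
$$ (b,b')=i(a,a')+j(c,c'). $$
Then $j=ab'-a'b\ll sT$, and $i\ll sT$ because $b=ia+jc$. Call the sequence of primitive vectors $(i,j)$ the \emph{shape} of the walk. There are at most $\exp(O((\log T)^2))$ shapes.

The shape determines the labels $\ell_1,\dots,\ell_{2s}$ of the steps, and it determines which steps use the same edge. The walks of a given shape correspond bijectively to the coprime pairs $\bx=(a,c)$ in the convex region defined by $0\le c<a$ and by the conditions $Q<ia+jc\le6Q$. The weight of the walk is
$$ \prod_{k\le2s}W_{\ell_k}(F_k(\bx)), $$
where $F_k$ is the product of the two linear forms $ia+jc$ at the ends of step $k$.

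Fix a shape in which the edge of step $k_0$ is used only once. Distinct vectors $(i,j)$ of the shape are not proportional, because they are primitive and $ia+jc>0$. Their determinants are $O(s^2T^2)$, so they are not proportional modulo $p$ either. Hence, modulo $p$, no $F_k$ is zero, and $F_{k_0}$ is not proportional to any $F_k$ with $k\ne k_0$. Put $D=p^{2^{-r-3}}$. This exceeds the number of shapes, so it suffices to show that our shape contributes $O_r(Q^2/D)$.

\emph{Cancellation within a shape.} We detect $(a,c)=1$ by $\sum_{d\mid(a,c)}\mu(d)$. The terms with $d>D$ contribute $O(Q^2/D)$. For fixed $d\le D$ the summand has the form $G(\bx)\prod_{i=0}^rG_i(\bx)$, where
$$ G(\bx)=\prod_{k\le2s}\prod_{i\le r}f_p(\nu_i\ell_kF_k(\bx)), $$
each $G_i$ is bounded by $1$ and has period $q_i$ in both variables, and $q_0=dT<p$.

Replace $\bx$ by $\bx+\sum_{i=0}^rq_i\bh_i$ in the summand, and average over $\bh_i\in\{0,\dots,p-1\}^2$. By convexity of the region, this changes the sum by $O_r(Q^{7/5})$. The factor $G_i$ does not depend on $\bh_i$, and $q_i\bh_i$ is uniformly distributed in $\F_p^2$. So $r+1$ applications of the Cauchy--Schwarz inequality bound the average by $\mathcal U^{2^{-r-1}}$, where
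$$ \mathcal U=\mathop{\E}_{\bx,\bh_0,\dots,\bh_r\in\F_p^2}\ \prod_{\iota\in\{0,1\}^{r+1}}G(\bx+\iota\cdot\bh). $$

Multiply $\bx$ and all the $\bh_i$ by $u\in\F_p^\times$, and average over $u$. The product becomes
$$ \prod_{i,k,\iota}f_p(c_{i,k,\iota}u^2),\qquad c_{i,k,\iota}=\nu_i\ell_kF_k(\bx+\iota\cdot\bh). $$
If $(i,k,\iota)\ne(1,k_0,0)$, then $c_{1,k_0,0}\pm c_{i,k,\iota}$ is a nonzero quadratic polynomial in $(\bx,\bh)$. Indeed, if $\iota\ne0$ it depends on $\bh$. If $\iota=0$ and $k\ne k_0$, the forms $F_k$ and $F_{k_0}$ are not proportional. In the remaining case we use $\nu_1\not\equiv\pm\nu_i$. So Lemma~\ref{lem:products} applies outside a proportion $O_r(s/p)$ of the $(\bx,\bh)$, and $\mathcal U\ll_rp^{-1/2}$.

Each $d\le D$ therefore contributes $\ll_rQ^2D^{-2}+Q^{7/5}\ll Q^2D^{-2}$. Summing over $d$ completes the proof.
\end{proof}

\subsection{Trilinear forms with almost independent coefficients}

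\begin{lemma}\label{lem:trilinear}
Let $t,j,d,\Delta$ be positive integers. Let $E$ be a finite set, with maps $\nu:E\to\Z$ and $\pi_i:E\to V_i$ for $i=1,2,3$. Suppose that the fibres of $\nu$, of $(\pi_1,\pi_2)$ and of $(\pi_1,\pi_3)$ have at most $\Delta$ elements, and that
$$ |E|\le Z,\qquad|V_1|\le Z/d,\qquad|V_1||V_2||V_3|\le Z^2/d . $$
Let $(y_e)_{e\in E}$ be random variables in $[-1,1]$ such that $|\E\,y_{e_1}\cdots y_{e_{4t}}|\le\eta$ whenever some value occurs exactly once among $\nu(e_1),\dots,\nu(e_{4t})$. Let $u_i(v)$, for $v\in V_i$, be arbitrary complex random variables on the same space, bounded by $1$. Put $Y_e=y_e\prod_{i\le3}u_i(\pi_ie)$. Then
$$ \sum_{e\in E}|\E\,Y_e|^{2j}\ll_tZ^{1+1/2t}\big(\eta^{j/2t}+\Delta^{1/2}d^{-1/4}\big). $$
The implied constant does not depend on $j$.
\end{lemma}

\begin{proof}
Take $2j$ independent copies of the probability space. Replace each $y_e$ and each $u_i(v)$ by the product of its copies, $j$ of which are conjugated. The hypotheses then hold with $\eta^{2j}$ in place of $\eta$, and the sum to be bounded becomes $\E\,S$, where $S=\sum_eY_e$.

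Split the fibres of $\pi_1$ into at most $2|V_1|$ groups, each of size at most $2Z/|V_1|$. By the Cauchy--Schwarz inequality,
$$ |S|^2\le2|V_1|\Big(\Delta Z+\Big|\sum_{(e,e')}Y_e\overline{Y_{e'}}\Big|\Big), $$
where $(e,e')$ runs over the pairs in a common group with $\nu(e)\ne\nu(e')$. Put $R=Z^2/(d|V_1|)$. There are at most $2dR$ such pairs, and $|V_2||V_3|\le R$.

View $(e,e')$ as an edge of a bipartite multigraph, from $(\pi_2e,\pi_3e')$ to $(\pi_2e',\pi_3e)$. Then $Y_e\overline{Y_{e'}}$ is the product of $y_ey_{e'}$, a function of each endpoint, and $|u_1(\pi_1e)|^2$. We may omit this last factor, since $u_1$ is constant on each group and can be discarded in the Cauchy--Schwarz step. Split the vertices into copies of degree at most $d$. This leaves at most $3R$ vertices on each side. If $\bA$ is the matrix of this graph with edge weights $y_ey_{e'}$, we obtain
\begin{equation}\label{eq:S2}
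|S|^2\ll Z^2d^{-1}(\Delta+\|\bA\|).
\end{equation}

We bound $\E\|\bA\|^{2t}$ by $\E\tr(\bA\bA^*)^t$. This is a sum over at most $3Rd^{2t}$ closed walks, each involving $4t$ elements of $E$. A walk in which some value of $\nu$ occurs exactly once contributes at most $\eta^{2j}$. Any other walk involves at most $2t$ values of $\nu$. The two values in a step are distinct, so at least $t$ of its steps involve a value seen at an earlier step.

From a given vertex, such a step can be made in at most $8t\Delta^2$ ways. Indeed, there are at most $2\cdot4t\cdot\Delta$ ways to choose which of $e,e'$ has an old value, and to choose that element. For the other element we then know $\pi_1$ and one of $\pi_2,\pi_3$. Hence
$$ \E\|\bA\|^{2t}\le3R\big(d^{2t}\eta^{2j}+4^td^t(8t\Delta^2)^t\big). $$
Since $R\le Z^2$, the lemma follows from~\eqref{eq:S2} and H\"older's inequality.
\end{proof}

\subsection{Admissible integers}

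Fix $\vartheta>1/\log3$, and then a prime $q_*$ so large that
$$ \vartheta_1:=\vartheta\Big(1-\frac1{q_*-1}\Big)>\frac1{\log3}. $$
Call a prime \emph{special} if it is $1$ modulo $q_*$, and \emph{ordinary} otherwise. Implied constants may depend on these choices. Given $0<\gamma\le1/100$ and $\rho>0$, we call a squarefree integer $m$ \emph{$(\gamma,\rho)$-admissible} if the following hold.
\begin{enumerate}[(i)]
\item It has a divisor $pPab$, where $p,P$ are special primes, $a,b$ are products of ordinary primes, and
$$ X^\rho<p,P\le\min(a,b)^{1/10},\qquad 1/3\le a/b\le3,\qquad ab\le X^{\gamma/20}. $$
\item At least $(\log\log L)^{1/2}$ of the dyadic intervals inside $(L,\exp((\log L)^2)]$ contain a special prime factor of $m$.
\item $\tau(m)\le L^{1/\rho}$.
\end{enumerate}

\begin{lemma}\label{lem:random}
Let $\cA$ be a random set containing each prime $p$ independently with probability $\varpi_p=\vartheta/p+O(p^{-5/4})$. Given $\gamma$ and $\delta>0$, for all small enough $\rho>0$ and all large $X$, the product of the primes of $\cA$ up to $X^\gamma$ satisfies {\rm(i)} and {\rm(ii)} with probability $1-O(\delta)$.
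\end{lemma}

\begin{proof}
For large $Y$, let $\cA_Y$ be the set of ordinary primes of $\cA$ up to $Y$. Let $\cS_Y$ be the union of the intervals $[Z-1,Z+1]$, where $Z$ runs over the sums $\sum_{p\in\cA_Y}s_p\log p$ with $s_p\in\{0,\pm1\}$. Call $Y$ \emph{good} if
$$ \cS_Y\subset[-C\log Y,C\log Y]\quad\text{and}\quad\operatorname{meas}\cS_Y\ge C^{-1}\log Y. $$
We claim that $Y$ is good with probability $1-O(\delta)$ if $C=C(\delta)$ is large.

The first condition follows from Markov's inequality. For the second, let $Z,Z'$ be independent sums as above, with the $s_p$ chosen uniformly. The Cauchy--Schwarz inequality and the Fej\'er kernel give
$$ \frac1{\operatorname{meas}\cS_Y}\ll\mathbb P(|Z-Z'|\le2)\ll\int_0^1\Phi(t)\dd t,\qquad\Phi(t)=\prod_{p\in\cA_Y}\Big(\frac{1+2\cos(t\log p)}3\Big)^2. $$
For $1/\log Y\le t\le1$, let $N(t)$ count the primes of $\cA_Y$ exceeding $\e^{1/t}$. Then $\Phi(t)\le3^{-N(t)}\Psi(t)$, where
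$$ \Psi(t)=\prod_{p\in\cA_Y,\ p>\e^{1/t}}\Big(1+\frac{4\cos(t\log p)+2\cos(2t\log p)}3\Big)\ge0. $$
For $j=1,2$, the sum of $\varpi_p\cos(jt\log p)$ over ordinary $p\in(\e^{1/t},Y]$ is $O(1)$, by the prime number theorem in progressions. Hence $\E\,\Psi(t)\ll1$.

Also $\E\,N(t)=\vartheta_1\log(t\log Y)+O(1)$. Fix $\vartheta_2\in(1/\log3,\vartheta_1)$, and apply Chernoff's bound at the points $t=\e^i/\log Y$. With probability at least $1-\delta$ we have $N(t)\ge\vartheta_2\log(t\log Y)-O_\delta(1)$ for all $t$ in our range. The expectation of $\int_0^1\Phi$, restricted to this event, is
$$ \ll_\delta\frac1{\log Y}+\int_{1/\log Y}^1(t\log Y)^{-\vartheta_2\log3}\dd t\ll\frac1{\log Y}. $$
Markov's inequality proves the claim.

Now condition on $\cA_Y$, and suppose that $Y$ is good. Let $\cS'$ be the union of those intervals $[Z-1,Z+1]$ which meet $[(4C)^{-1}\log Y,\infty)$. As $\cS_Y$ is symmetric, $\operatorname{meas}\cS'\ge(4C)^{-1}\log Y$. With probability $\gg_C1$, the set $\cA$ contains an ordinary prime $p_1\in(Y,Y^{1+1/8C}]$. The ordinary primes $p_2$ with $\log(p_2/p_1)\in\cS'$ lie in $(Y^{1+1/8C},Y^{C+2}]$, and the sum of their reciprocals is $\gg_C1$. So, with probability at least some $c=c(\delta)\in(0,1)$, both $p_1$ and such a $p_2$ can be found in $\cA$. For a suitable choice of $(s_p)$, the coprime numbers
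$$ a=p_1\prod_{s_p=1}p,\qquad b=p_2\prod_{s_p=-1}p $$
then exceed $Y$ and satisfy $|\log(a/b)|\le1$.

We make this attempt at each of the scales $Y_i=Y_0^{(C+2)^i}$, for $0\le i<I$. With probability $1-O(\delta)$, at least half of them are good. By successive conditioning, the probability that this happens and all attempts fail is at most $(1-c)^{I/2}$. This is less than $\delta$ for a suitable $I=I(\delta)$.

Choose $Y_0$ so that $Y_I=X^{\delta\gamma}$. By Markov's inequality, the product of all primes of $\cA$ up to $Y_I$ is at most $X^{\gamma/20}$ with probability $1-O(\delta)$. If $\rho$ is small, $\cA$ contains two special primes in $(X^\rho,Y_0^{1/10}]$ with probability at least $1-\delta$. This gives (i).

The interval $(2^j,2^{j+1}]$ contains a special prime of $\cA$ with probability $\asymp1/j$, independently for different large $j$. Over the range in (ii) these probabilities sum to $\asymp\log\log L$. So (ii) holds with probability $1-o(1)$, by Chebyshev's inequality.
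\end{proof}

\begin{corollary}\label{cor:admissible}
Take $\vartheta=1$. Given $\gamma$ and $\epsilon>0$, there is $\rho>0$ such that, for $X^\epsilon\le M\le X$, all but at most $\epsilon M$ of the squarefree $m\sim M$ are $(\gamma,\rho)$-admissible.
\end{corollary}

\begin{proof}
Choose $m\sim M$ uniformly. By the fundamental lemma of Kubilius~\cite[Chapter~3]{Elliott}, the set of $p\le X^{\gamma'}$ with $p\,\|\,m$ is within $\epsilon/3$ in total variation of the model with $\varpi_p=(p-1)/p^2$, provided that $\gamma'\le\gamma$ is small enough. Lemma~\ref{lem:random} with $\gamma'$ then deals with (i) and (ii). Since $\omega(m)$ has mean $O(\log L)$, condition (iii) fails for $O(\rho M)$ squarefree $m$.
\end{proof}

\section{Argument for the bilinear bound}

In view of Corollary~\ref{cor:admissible}, Theorem~\ref{thm:bilinear} follows from the next statement.

\begin{proposition}\label{prop:typeII}
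Fix $\gamma,\rho,A,B>0$ with $\gamma\le1/100$. Let $M\le X^{1/2-\gamma}$. Let $\beta_n\ll\tau(n)^B$ be supported on integers $n\le BX/M$ with $P^+(n)\le X^{1/2-\gamma}$. Then
$$ \sum_{\substack{m\sim M\\(\gamma,\rho)\text{-admissible}}}\Big|\sum_n\beta_n\mu^2(mn)\Kl(1,mn)\Big|\ll\frac X{L^A}. $$
\end{proposition}

\subsection{Initial setup}

We have $\mu^2(mn)\Kl(1,mn)=\tau(m)\tau(n)f_{mn}(1)$, and $\tau(m)\le L^{1/\rho}$. After increasing $A$ and $B$, it suffices to show that
\begin{equation}\label{eq:target}
\sum_{m,n}\alpha_m\beta_nf_{mn}(1)\ll XL^{-A}
\end{equation}
for $|\alpha_m|\le1$ supported on admissible $m\sim M$. We may assume that $\beta_n=0$ for $n\le X^{1-\gamma/10}/M$. Let $A_1$ be a large integer, and put
$$ t=\lceil100/\rho\rceil,\qquad k=20(12A_1t+1),\qquad H=\lceil L^{1/10}\rceil. $$

Partition the special primes of each dyadic interval inside $(L,\exp((\log L)^2)]$ into blocks of between $H$ and $2H$ primes. Given $k$ blocks in distinct dyadic intervals, let $\Lambda$ be the set of products of one prime from each. If $T$ is the least common multiple of $\Lambda$, then
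\begin{equation}\label{eq:Lambda}
|\Lambda|\ge L^{k/10},\qquad\log L\le\log T\le L^{1/5}.
\end{equation}
A \emph{box} is a set
$$ \Omega=\{(p,\ell,a,b):\ p\in\cP,\ \ell\in\Lambda,\ Q<a,b\le6Q\}, $$
where $Q\le X^{\gamma/40}$ is a power of $2$, and $\cP$ is the set of primes in a dyadic interval inside $(X^\rho/2,Q^{1/5}]$. We write $m_0=p\ell ab$, and let $M_\Omega$ be the least value of $m_0$ on $\Omega$. Then $m_0\asymp M_\Omega\le X^{\gamma/10}$ on $\Omega$, and
\begin{equation}\label{eq:boxes}
\sum_\Omega\frac{|\Omega|}{M_\Omega}\ll L\Big(\sum_{p\le X}\frac1p\Big)^{k+1}\ll L^2.
\end{equation}

Each admissible $m$ can be written as $m_0Pm_1$, where $m_0$ comes from a point of a box and $X^\rho<P\le Q^{1/5}$. We fix one box, point and factorization for each $m$.

From now on fix $\Omega$, and give it the uniform probability measure. Let $E$ be the set of triples $e=(P,m_1,n)$ such that $(P,m_1)$ occurs in a factorization assigned to $\Omega$, $\beta_n\ne0$, and
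$$ \nu=\nu(e):=Pm_1n $$
is squarefree. Let $\alpha(P,m_1)$ be the random variable which equals $\alpha_{m_0Pm_1}$ when the point of $\Omega$ gives the chosen factorization of $m_0Pm_1$, and $0$ otherwise. The contribution of $\Omega$ to~\eqref{eq:target} is
$$ |\Omega|\sum_{e\in E}\beta_n\,\E\,Y_e,\qquad Y_e=\alpha(P,m_1)f_{m_0\nu}(1). $$
We shall prove that
\begin{equation}\label{eq:exceptional}
\#\{e\in E:\ |\E\,Y_e|>L^{-A_1}\}\ll X^{1-\rho/30}/M_\Omega .
\end{equation}
Since $Pm_1\asymp M/M_\Omega$, we have $\sum_e|\beta_n|\ll L^{O_B(1)}X/M_\Omega$. So~\eqref{eq:exceptional} and~\eqref{eq:boxes} imply~\eqref{eq:target} when $A_1$ is large in terms of $A$ and $B$.

\subsection{Almost independence}

Let $\chi(a)$ be $1$ if all prime factors of $a$ are ordinary, and $0$ otherwise. Define
$$ y_e=\chi(a)\chi(b)f_{m_0}(\nu)f_P(m_0\nu/P). $$

\begin{lemma}\label{lem:independent}
If $\nu(e_1)\ne\nu(e_i)$ for $2\le i\le4t$, then $|\E\,y_{e_1}\cdots y_{e_{4t}}|\le L^{-12A_1t}$.
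\end{lemma}

\begin{proof}
Write $\nu_i,P_i$ for the values of $\nu,P$ at $e_i$. Only $O(1)$ primes of $\cP$ divide $\prod_i\nu_i\prod_{i\ge2}(\nu_1^2-\nu_i^2)$, and they contribute $O(X^{-\rho/2})$. Fix any other $p\in\cP$. By~\eqref{eq:f},
$$ f_{m_0}(\nu_i)=f_p(\nu_i\ell ab)\,f_\ell(\nu_ipab)\,f_a(\nu_ip\ell b)\,f_b(\nu_ip\ell a). $$
The product of the $y_{e_i}$ vanishes unless $(a,b)=(ab,T)=1$. Its sum over $\ell,a,b$ is thus the sum of Proposition~\ref{prop:farey}, with $r=4t$, $q_i=P_i$ and
\begin{align*}
U_a(c)&=\chi(a)\prod_if_a(\nu_ipc),& V_b(c)&=\chi(b)\prod_if_b(\nu_ipc),\\
H_\ell(c)&=\prod_if_\ell(\nu_ipc),& g_i(c)&=f_{P_i}(pc\nu_i/P_i).
\end{align*}
The hypotheses hold by~\eqref{eq:Lambda} and the choice of $p$. The average over $\ell,a,b$ is therefore $\ll(\log T/|\Lambda|)^{1/2}\le L^{1/10-k/20}$, which suffices.
\end{proof}

\subsection{Bounding the number of exceptional triples}

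Let $e\in E$ and $W=m_1n$. Then $W\ge X^{1-\gamma/4}$ and $P\le X^{\gamma/200}$. So $m_1$, every prime factor of $n$, and $W^{2/5}$ are all at most $W^{1/2}/P$.

List $m_1$ and the prime factors of $n$, adding factors $1$ if there are fewer than four entries. While there are at least five entries, replace the two smallest by their product, which is at most $W^{2/5}$. We end with
$$ W=W_0W_1W_2W_3,\qquad W_i\le W^{1/2}/P,\qquad m_1\mid W_0. $$
If $W_0W_1\le W^{1/2}P^{-1/4}$, put $(N_1,N_2,N_3)=(W_0W_1,W_2,W_3)$ and $i_0=1$. Otherwise $W_2W_3\le W^{1/2}P^{1/4}$, and we put $(N_1,N_2,N_3)=(W_2W_3,W_0,W_1)$ and $i_0=2$. In both cases $\nu=PN_1N_2N_3$ and $m_1\mid N_{i_0}$.

Split $E$ into $O(L^4)$ classes according to $i_0$ and the dyadic intervals containing $P,N_1,N_2,N_3$. Fix a class, on which $P\asymp P_*$ and $W\asymp W_*$, say. Let $\pi_ie$ be the pair $(N_i,\ \nu/N_i\bmod N_i)$, to which we append $(P,m_1)$ when $i=i_0$. Let $V_i$ be the image of $\pi_i$. By~\eqref{eq:f},
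$$ Y_e=y_e\,\alpha(P,m_1)\prod_{i\le3}f_{N_i}(m_0\nu/N_i), $$
which has the form required in Lemma~\ref{lem:trilinear}.

By the divisor bound, the class has at most $Z$ elements for some $Z=P_*W_*X^{o(1)}$, and
$$ |V_1|\le W_*P_*^{1/2}X^{o(1)},\qquad|V_1||V_2||V_3|\le W_*^2P_*X^{o(1)}. $$
So we may take $d=\lfloor X^{\rho/3}\rfloor$. The pair $(\pi_1e,\pi_2e)$ determines $N_1$, $N_2$ and $PN_3\bmod N_1N_2$. As $PN_3\le N_1N_2$, it determines $\nu$. The same holds for $(\pi_1e,\pi_3e)$. Hence we may take $\Delta=X^{o(1)}$.

We apply Lemma~\ref{lem:trilinear} with $\eta=L^{-12A_1t}$, as Lemma~\ref{lem:independent} allows, and with
$$ j=\Big\lfloor\frac{\rho L}{60A_1\log L}\Big\rfloor. $$
Then $L^{2jA_1}\le X^{\rho/30}$, $\eta^{j/2t}=X^{-\rho/10+o(1)}$ and $Z^{1/2t}\le X^{\rho/100}$. The number of $e$ in the class with $|\E\,Y_e|>L^{-A_1}$ is therefore at most
$$ L^{2jA_1}\sum_e|\E\,Y_e|^{2j}\ll ZX^{\rho/30+\rho/100-\rho/12+o(1)}=ZX^{-\rho/25+o(1)}. $$
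Since $Z\le X^{1+o(1)}/M_\Omega$, this proves~\eqref{eq:exceptional}, and with it Proposition~\ref{prop:typeII}.\qed

\section{Argument for the sums over primes}

\subsection{Initial setup}

Fix $z\in\C$, $0<\sigma\le1/20$, and a smooth function $\phi$ with compact support in $(0,\infty)$. For $n>1$ put
$$ g(n)=z^{\omega(n)-1}\1_{P^-(n)>X^\sigma}, $$
with the convention $0^0=1$. When $z=0$, this picks out the primes above $X^\sigma$ among the squarefree integers. Let
$$ S(m)=\sum_ng(n)\mu^2(mn)\phi\Big(\frac{mn}X\Big)\Kl(1,mn). $$

\begin{proposition}\label{prop:sieve}
Fix $0<\gamma\le\sigma/10$ and $\rho,A>0$. Let $1\le M\le X^{1/2-\sigma}$. For $(\gamma,\rho)$-admissible $m\sim M$ we have
$$ |S(m)|\le C\gamma^{1/20}\kappa(m)\frac X{ML}+R(m), $$
where $C$ depends only on $z,\sigma,\phi$, and the $R(m)\ge0$ have sum $O(XL^{-A})$.
\end{proposition}

To prove this, put $y=X^\gamma$ and $D=X^{1/2}/(My)$, so that $D\ge X^{9\sigma/10}$. Let $h$ and $\lambda$ be the multiplicative functions supported on squarefree numbers with
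$$ h(p)=z\1_{p>X^\sigma},\qquad\lambda(p)=h(p)-1. $$
Fix a smooth function $\psi$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. We compare $g$ with
$$ w(n)=\sum_{d\mid n}\lambda(d)\psi\Big(\frac{\log(d/D)}{\log y}\Big). $$
Write $S(m)=S_I(m)+S_{II}(m)+S_C(m)$. In $S_I$ we replace $g$ by $w$. In the other two sums we replace $g$ by $g-w$, and require $P^+(n)\le X^{1/2}/y$ in $S_{II}$ and $P^+(n)>X^{1/2}/y$ in $S_C$.

We take $R(m)=|S_I(m)|+|S_{II}(m)|$. In $S_I$ we have $md\le2X^{1/2-\gamma}$, so Lemma~\ref{lem:typeI} and the divisor bound give a power saving for $\sum_m|S_I(m)|$. For $S_{II}$ we remove $\phi$ by Mellin inversion and apply Proposition~\ref{prop:typeII}. Only $S_C$ remains.

\subsection{Bounding the central sum $S_C$}

\begin{lemma}
For every squarefree $m\sim M$ we have $S_C(m)\ll_{z,\sigma,\phi}\gamma^{1/20}\kappa(m)X/(ML)$.
\end{lemma}

\begin{proof}
Implied constants in this proof are independent of $\gamma$. Write $n=pn'$ with $p=P^+(n)>X^{1/2}/y\ge D$. Then $g(n)=h(n')$ and $w(n)=w(n')$. These are equal if $n'\le D/y$. Since $n\asymp X/M$, we may therefore assume that
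$$ \xi:=\frac{\log(n'/D)}{\log y}\in(-1,3]. $$
Let $\psi_\xi(v)=(1-\psi(\xi-v))(1-\psi(v))$. This function is supported in $[-1,4]$, and its derivatives are bounded uniformly in $\xi$. We pass to complementary divisors, and note that $\lambda=-1$ at the primes up to $y^4\le X^\sigma$. This gives
$$ h(n')-w(n')=\lambda(n')\sum_{d\mid n',\ P^+(d)\le y^4}\mu(d)\psi_\xi\Big(\frac{\log d}{\log y}\Big). $$
Here $\lambda(n')\ll1$. By Fourier inversion,
\begin{equation}\label{eq:fourier}
h(n')-w(n')\ll\int_\R\frac{b_t(n')}{(1+|t|)^{20}}\dd t,
\end{equation}
where $b_t$ is multiplicative, with $b_t(p)=\min(2,|t|\log p/\log y)$ for $p\le y^4$ and $b_t(p)=1$ otherwise.

Next we sum over $p\ll X/(Mn')$. Put $U=\gamma^{-1/40}$, and write $n'=n_1n_2$ with $P^+(n_1)\le X^{1/U}<P^-(n_2)$. If $n_1\le D^{1/2}$, the range of $p$ is longer than $mn_1$ by a factor $\gg D^{1/2}/y\ge X^{\sigma/4}$. We use Weil's bound at $n_2p$, and~\eqref{eq:BT} with $q=mn_1$, to get
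$$ \sum_p\mu^2(mn'p)|\Kl(1,mn'p)|\ll\kappa(m)\kappa(n_1)\tau(n_2)\frac X{Mn'L}. $$
If $n_1>D^{1/2}$, we take $q=m$ instead. This gives the same bound with $\kappa(n_1)\tau(n_2)$ replaced by
$$ \tau(n')\le\tau(n')(n_1D^{-1/2})^{U/L}\le\e^{-\sigma U/4}6^{\omega(n')}. $$
Define multiplicative functions by $h_1(n')=\kappa(n_1)\tau(n_2)$ and $h_2(n')=6^{\omega(n')}$. Then, by~\eqref{eq:fourier},
$$ S_C(m)\ll\frac{\kappa(m)X}{ML}\int_\R\frac{\Sigma_1(t)+\e^{-\sigma U/4}\Sigma_2(t)}{(1+|t|)^{20}}\dd t,\qquad\Sigma_i(t)=\sum_{D/y<n'\le Dy^3}\frac{\mu^2(n')b_t(n')h_i(n')}{n'}. $$

The range of $n'$ is covered by $O(\gamma L)$ dyadic intervals. So~\eqref{eq:shiu} with $q=1$ gives
$$ \Sigma_i(t)\ll\gamma\exp\Big(\sum_{p\le X}\frac{b_t(p)h_i(p)}p\Big). $$
We have $\sum_{p\le y^4}b_t(p)/p\le2\log(2+|t|)+O(1)$, and $\kappa(p)\le9/10$ for $p>y^4$ by~\eqref{eq:kappa}. Therefore
$$ \Sigma_1(t)\ll(2+|t|)^{12}\gamma^{1/10}U^2,\qquad\Sigma_2(t)\ll(2+|t|)^{12}\gamma^{-5}. $$
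Since $U^2=\gamma^{-1/20}$ and $\e^{-\sigma U/4}\ll\gamma^6$, the lemma follows, and so does Proposition~\ref{prop:sieve}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
We may assume that $\epsilon\le1/5$. Take $X=Mx$, $z=0$, $\vartheta=1$ and $\sigma=\epsilon/4$, so that $X^\sigma\le M\le X^{1/2-\sigma}$. The primes dividing $m$ contribute $x^{o(1)}$, which is negligible because $\kappa(m)\ge x^{-o(1)}$.

The condition $p\le x$ reads $mp/X\le m/M$. By~\eqref{eq:BT}, we can replace it by a smooth weight $\phi(mp/X)$, with an error of at most $\epsilon\kappa(m)\pi(x)/4$. Here $\phi$ is taken from a finite family depending only on $\epsilon$.

Choose $\gamma$ so that the first term in Proposition~\ref{prop:sieve} is at most $\epsilon\kappa(m)\pi(x)/4$ for each $\phi$ in the family. By Corollary~\ref{cor:admissible}, choose $\rho$ so that at most $\epsilon M/2$ squarefree $m\sim M$ are not admissible. Admissible $m$ have $\kappa(m)\ge L^{-C_0/\rho}$. If $A$ is large, only $o(M)$ of them can have $R(m)>\epsilon\kappa(m)\pi(x)/4$.
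\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mobius}]
Put $X=x$ and $\vartheta=8|z|/3\pi>1/\log3$. After changing the sign of $z$, we must show that the sum of $\mu^2(N)z^{\omega(N)}\Kl(1,N)$ over $N\le X$ is $o(XL^{\vartheta-1})$. Implied constants may depend on $z$.

Let $v(m)=\mu^2(m)|z|^{\omega(m)}\kappa(m)$. Let $m\le X^{1/3}$ and $u\ge1$, and let $J\subset(0,X]$ be an interval with $|J|\ge X^{1/2}$. Weil's bound at $n$ and~\eqref{eq:shiu} give
\begin{equation}\label{eq:trivial}
\sum_{n\in J,\ P^-(n)>X^{1/u}}\mu^2(mn)|z|^{\omega(mn)}|\Kl(1,mn)|\ll v(m)u^{2|z|}\frac{|J|}L .
\end{equation}

Fix a small $\sigma$, and write $N=mn$ with $P^+(m)\le X^\sigma<P^-(n)$. Suppose first that $m>X^{1/4}$. Multiply the prime factors of $N$ in increasing order until the product $m'$ first exceeds $X^{1/4}$. Then $m'\le X^{1/3}$, and $X^{1/(u+1)}<P^+(m')\le X^{1/u}$ for an integer $u\ge\lfloor1/\sigma\rfloor$. Rankin's trick with exponent $u/L$, together with~\eqref{eq:kappa}, bounds the sum of $v(m')/m'$ for a given $u$ by $O(\e^{-u/4}L^\vartheta)$. By~\eqref{eq:trivial}, these $N$ contribute
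$$ \ll XL^{\vartheta-1}\sum_{u\ge\lfloor1/\sigma\rfloor}u^{2|z|}\e^{-u/4}\ll\sigma XL^{\vartheta-1}. $$

The weights $v(m)/m$, on integers with $P^+(m)\le X^\sigma$, have total mass $O(L^\vartheta)$. After normalization, they make the events $p\mid m$ independent, with probabilities
$$ \frac{v(p)}{p+v(p)}=\frac\vartheta p+O(p^{-5/4}). $$
Put $\delta=\sigma^{1+2|z|}$. By Lemma~\ref{lem:random}, and Markov's inequality for (iii), for each $\gamma\le\sigma/10$ there is $\rho$ such that the non-admissible $m$ have mass $O(\delta L^\vartheta)$. By~\eqref{eq:trivial}, those with $m\le X^{1/4}$ contribute $O(\sigma XL^{\vartheta-1})$.

For admissible $m\le X^{1/4}$, we replace the condition $mn\le X$ by $\phi(mn/X)$. Here $0\le\phi\le1$ is smooth, compactly supported in $(0,1)$, and equal to $1$ on $[\delta,1-\delta]$. By~\eqref{eq:trivial} the error is again $O(\sigma XL^{\vartheta-1})$. What remains is $\sum_mz^{\omega(m)+1}S(m)$. We apply Proposition~\ref{prop:sieve} on dyadic ranges of $m$, noting that $|z|^{\omega(m)}\le L^{O(1/\rho)}$. The sum is at most
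$$ \big(O_\sigma(\gamma^{1/20})+o(1)\big)XL^{\vartheta-1}. $$
We choose $\gamma$ small in terms of $\sigma$, and then let $\sigma\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:signs}]
Put $K(m,c)=|\Kl(\bar c^2,m)|/\kappa(m)$ and $N=\pi(2x)-\pi(x)$. Almost all squarefree $m\sim M$ have $\tau(m)\le\log x$, and then $K(m,c)\le(\log x)^{O(1)}$. So the Barban--Davenport--Halberstam theorem and the Cauchy--Schwarz inequality give $\sum_{p\sim x}K(m,p)=(1+o(1))N$ for all but $o(M)$ squarefree $m\sim M$.

Let $\sigma$ be small in terms of $\epsilon$, and write $m=m_1m_2$ with $P^+(m_1)\le x^\sigma<P^-(m_2)$. Discarding $O(\sqrt\sigma M)$ values of $m$, we may assume that $m_1\le x^{\sqrt\sigma}$. We have $K(m,p)\ll_\sigma K(m_1,pm_2)$.

Given $\delta>0$, choose a polynomial $F\ge0$ whose Sato--Tate mean $\bar F$ is at most $\delta$, and which is at least $1$ on some interval $[-c,c]$ with $c>0$. Consider the sum of $F(\Kl(\bar n^2,p))$ over an arithmetic progression of $H$ terms inside $[1,p)$. By the P\'olya--Vinogradov bound for symmetric powers of Kloosterman sums~\cite[Corollaire~2.9]{Michel}, it equals $H\bar F+O_F(\sqrt p\log p)$. Since $M\ge x^{1/2+\epsilon}$, an upper bound sieve in each class of $m_2$ modulo $m_1$ gives
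$$ \sum_{m_2\sim M/m_1,\ P^-(m_2)>x^\sigma}K(m_1,pm_2)F\big(\Kl(\overline{m_1m_2}^2,p)\big)\ll_\sigma\frac{\delta M}{m_1\log x}. $$

Sum this over $m_1$ and $p\sim x$, and take $\delta$ small. For all but $\epsilon M/2$ of the squarefree $m\sim M$, the primes with $|\Kl(\bar m^2,p)|\le c$ then contribute at most $N/2$ to $\sum_pK(m,p)$. By~\eqref{eq:twisted}, all but $o(M)$ of these $m$ satisfy
$$ \sum_{p\sim x}|\Kl(1,mp)|\ge c\,\kappa(m)N/3 . $$
Now apply Theorem~\ref{thm:primes} at $x$ and at $2x$, with a parameter small in terms of $c$ and $\epsilon$. Outside a further $\epsilon M/4$ values of $m$, the signed sum is strictly smaller in modulus than this lower bound. Hence both signs occur.
\end{proof}

\end{document}
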